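\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title[The Stanley--Wilf theorem in every arity]{Distal Hereditary Classes and Permutation Patterns:\\ The Stanley--Wilf Theorem in Every Arity}
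\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marcus and Tardos proved that proper permutation classes grow at most exponentially, and their theorem has been extended, by way of twin-width, to NIP classes of ordered graphs and of tournaments. We extend it to relational structures of any arity, with distality in place of the order. Every distal hereditary class in a finite relational language has at most exponential growth, and is a first-order transduction of a proper permutation class.

We deduce that a hereditary class of ordered structures of arity at most $r$ has either at most $c^n$ or at least $\floor{n/r}!$ members of size $n$. There is a similar jump for every hereditary class without large symmetric members, such as a class of order types. A hereditary graph class has bounded twin-width exactly when it has a distal hereditary expansion. Finally, distality is characterized by finitely many obstructions, and so is decidable for finitely constrained classes.
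\end{abstract}

\maketitle

\section{Introduction}

A permutation pattern is a finite set with two linear orders, and a permutation class is a hereditary class of such structures. The Stanley--Wilf conjecture, proved by Marcus and Tardos \cite{MT}, says that a permutation class which is \emph{proper}, that is, omits some pattern, has at most $c^n$ members of size $n$. A model theorist expects a dividing line behind such a jump. Braunfeld's thesis \cite[Chapter 10]{Thesis} ends by proposing NIP and distality as the dividing lines for limit theories of permutation classes, and asks whether they can be decided from the forbidden patterns and what they mean combinatorially. We take up these questions for the theory of the class itself, in an arbitrary finite relational language.

For a class $\CC$ of finite structures, let $f_\CC(n)$ be the number of its members of size $n$, up to isomorphism. We call $\CC$ \emph{NIP}, or \emph{distal}, if every infinite model of $\Th(\CC)$ is so. An \emph{ordered} structure is one in which a distinguished symbol $<$ is a linear order.

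\begin{problem}\label{prob:main}
Determine which hereditary classes of ordered structures have at most exponential growth, and how slowly the others can grow.
\end{problem}

Balogh, Bollob\'as and Morris \cite{BBM} conjectured a jump from exponential to factorial growth for ordered graphs. They, and Klazar and Marcus \cite{KM}, extended the Marcus--Tardos bound to certain classes of ordered hypergraphs closed under removing edges. Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk \cite{TW4} solved Problem \ref{prob:main} for binary languages, where exponential growth, NIP and bounded twin-width coincide. Geniet and Thomass\'e \cite{GT} obtained the same equivalence for tournaments. These proofs work with adjacency matrices. In higher arity, Braunfeld and Laskowski \cite{BL2} proved that exponential growth implies NIP. We prove the converse for ordered structures, and show that permutation classes account for all the examples.

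\begin{theorem}\label{thm:ordered}
Let $\CC$ be a hereditary class of finite ordered structures, in a finite relational language of arity at most $r$. The following are equivalent.
\begin{enumerate}
\item $\CC$ is NIP.
\item There is a $c$ such that $f_\CC(n)\le c^n$ for all $n$.
\item $\CC$ is a first-order transduction of a proper permutation class.
\end{enumerate}
If these fail, then $f_\CC(n)\ge\floor{n/r}!$ for all $n$.
\end{theorem}

The lower bound is optimal up to an exponential factor (Example \ref{ex:sharp}).

The order can be replaced by a much weaker hypothesis. Call a structure \emph{symmetric} if every permutation of its universe is an automorphism, and call a hereditary class \emph{asymmetric} if its symmetric members have bounded size. Besides ordered structures and tournaments, this covers cyclic orders, order types of point sets in general position in $\mathbb R^d$, uniform chirotopes of a fixed rank at least $2$, rotation systems of complete graphs, and the leaf structures of binary trees. It also covers all their expansions. A hereditary class is distal iff it is NIP and asymmetric (Lemma \ref{lem:distal}).

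\begin{theorem}\label{thm:distal}
Let $\CC$ be an asymmetric hereditary class in a finite relational language. The following are equivalent.
\begin{enumerate}
\item $\CC$ is NIP, or equivalently distal.
\item There is a $c$ such that $f_\CC(n)\le c^n$ for all $n$.
\item $\CC$ is a first-order transduction of a proper permutation class.
\item $\CC$ is obtained from an NIP hereditary class of ordered structures by forgetting the order.
\end{enumerate}
If these fail, then $f_\CC(n)=\Omega(\floor{n/k}!)$, where $k$ depends only on the language.
\end{theorem}

Thus every distal hereditary class has at most exponential growth. NIP alone does not suffice, as the graphs of maximum degree $3$ show. The theorem also gives a model-theoretic description of twin-width, which mentions neither contraction sequences nor orders and makes sense in any arity.

\begin{corollary}\label{cor:tww}
A hereditary class in a finite relational language is a transduction of a proper permutation class iff it is the class of reducts of a distal hereditary class in some finite relational language. In particular, a hereditary class of graphs has bounded twin-width iff it has such an expansion.
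\end{corollary}

The Stanley--Wilf theorem says that among permutation classes there is a single obstruction to exponential growth. In general there are finitely many.

\begin{theorem}\label{thm:decide}
From a finite relational language one can compute a finite list of countable structures, such that a hereditary class is distal iff it contains the age of none of them. Given finitely many forbidden structures, it is decidable whether the corresponding class is distal. For asymmetric classes, and in particular for ordered ones, this decides whether the growth is at most exponential.
\end{theorem}

Section \ref{sec:background} collects the results we use. In Section \ref{sec:arrays} we find the obstructions in the ordered case and prove the lower bound. Section \ref{sec:decomp} decomposes the members of an NIP ordered class by merging intervals. The difficulty in higher arity is that a tuple may be spread over many intervals, so that its behavior is not visible in any two of them. Lemma \ref{lem:points} overcomes this by showing that the number of types of tuples over a set is controlled by the number of types of single points, for a larger set of formulas. In Section \ref{sec:coding} we count the decompositions and encode them by permutations. Section \ref{sec:unordered} constructs a suitable linear order on the members of any distal class.

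\section{Background}\label{sec:background}

Throughout, $L$ is a finite relational language of arity at most $r$, where $r\ge2$. Classes consist of finite structures and are closed under isomorphism. A \emph{limit} of a hereditary class $\CC$ is a structure all of whose finite substructures lie in $\CC$. Every model of $\Th(\CC)$ is a limit.

\subsection{Monadic NIP and Distality}

A structure is \emph{monadically NIP} if every expansion by unary predicates of every model of its theory is NIP. We say that a point \emph{breaks} an indiscernible sequence if the sequence is not indiscernible over it.

\begin{fact}[{\cite[Theorem 1.1]{BL1}, as corrected}]\label{fact:monNIP}
The following hold in a monadically NIP structure, for sequences of finite tuples with no first or last term.
\begin{enumerate}
\item \emph{(dp-minimality)} No point breaks each of two mutually indiscernible sequences.
\item \emph{(Triviality)} An indiscernible sequence that is indiscernible over each point of a set $B$ is indiscernible over $B$.
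\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorems 1.1--1.3]{BL2}}]\label{fact:hereditary}
Let $\CC$ be a hereditary class.
\begin{enumerate}
\item If $\CC$ is NIP, then every limit of $\CC$ is monadically NIP.
\item If $\CC$ is not NIP, then some limit contains tuples $\bar d_t$ $(t\in\Q)$ and points $c_{st}$ $(s<t)$ such that, for some existential formula $\varphi$ and all $s'<s<t<t'$,
\[
\varphi(\bar d_s,\bar d_t,c_{st})\wedge\neg\varphi(\bar d_{s'},\bar d_t,c_{st})\wedge\neg\varphi(\bar d_s,\bar d_{t'},c_{st}).
\]
\item If $\CC$ is not NIP, then $f_\CC(n)=\Omega(\floor{n/k}!)$ for some $k$.
\end{enumerate}
\end{fact}

In (2), any parameters of $\varphi$ are absorbed into the tuples $\bar d_t$.

We need only the following about distality \cite{Simon}. Distal theories are NIP, an infinite pure set is not distal, and a dp-minimal theory with no non-constant totally indiscernible sequence of points is distal. For the next lemma, compare \cite{BL3}.

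\begin{lemma}\label{lem:distal}
A hereditary class is distal iff it is NIP and asymmetric.
\end{lemma}
\begin{proof}
If there are arbitrarily large symmetric members, then some ultraproduct of them is interdefinable with an infinite pure set. Conversely, the infinite limits of an NIP class are dp-minimal, and a non-constant totally indiscernible sequence of points is an infinite symmetric substructure.
\end{proof}

\subsection{Permutations and Twin-Width}

\begin{fact}[\cite{MT}]\label{fact:MT}
For each $t$ there is a $c$ with the following property. If an $m\times m$ matrix has more than $cm$ marked entries, then its rows and its columns can each be divided into $t$ intervals so that each of the resulting $t^2$ blocks contains a mark.
\end{fact}

A class $\DD$ is a \emph{(first-order) transduction} of $\CC$ if its members can all be produced by one instance of the following scheme. Take a fixed number of copies of a member of $\CC$, with corresponding points linked. Add a fixed number of arbitrary unary predicates. Then use fixed formulas to define a subset and relations on it. Transductions compose and preserve monadic NIP. A proper permutation class has exponential growth \cite{MT}, so by Fact \ref{fact:hereditary} all its transductions are NIP. This gives $(3)\Rightarrow(1)$ in Theorems \ref{thm:ordered} and \ref{thm:distal}.

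In a binary structure, disjoint sets $P,Q$ form a \emph{homogeneous pair} if each binary relation is constant on $P\times Q$ and on $Q\times P$. A partition has \emph{degree} at most $d$ if each part forms a homogeneous pair with all but at most $d$ other parts. The structure has \emph{twin-width} at most $d$ if one can pass from the partition into singletons to the partition with one part, merging two parts at a time, through partitions of degree at most $d$ \cite{TW1}.

\begin{fact}[\cite{BNOST}]\label{fact:perm}
A class of binary structures has bounded twin-width iff it is a transduction of a proper permutation class.
\end{fact}

\section{Arrays and the Factorial Lower Bound}\label{sec:arrays}

In this section we reduce the configuration of Fact \ref{fact:hereditary}(2), which involves tuples of unknown length, to a single atomic formula.

\subsection{Arrays}

\begin{definition}
An \emph{array of length $s$} is a structure whose universe consists of the entries of $s$-tuples $\bar c_{ij}$ ($i,j\in\Q$), such that any two automorphisms of $(\Q,<)$, applied to the first and second indices respectively, induce an automorphism. We call $i$ the \emph{row} and $j$ the \emph{column}. The array is \emph{in} $\CC$ if it is a limit of $\CC$.

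A \emph{coordinate} is one of the $s$ families $x=(x_{ij})$ obtained by fixing a position in the tuples. A \emph{splitting} is a partition of the coordinates into $\bar u$ and $\bar v$ such that the quantifier-free type of $(\bar u_e,\bar v_{e'})$ is the same for all $e,e'\in\Q^2$.
\end{definition}

An array is specified by a finite table. The table gives the truth value of each atomic formula, including equality, in terms of the coordinates used and the order types of the rows and of the columns. A table specifies an array iff it makes equality a congruence, which is a finite check. So there are finitely many arrays of each length, and they can be listed effectively.

Suppose we are given $N\times N$ families of $s$-tuples in $L$-structures, for arbitrarily large $N$. By the product Ramsey theorem, there is an array each finite piece of which is realized on a subgrid of one of these families. We refer to this as \emph{extracting} an array.

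\begin{lemma}\label{lem:nosplit}
Suppose the hereditary class $\CC$ is not NIP. Then some array in $\CC$ has no splitting in which the non-constant coordinates depending only on the row lie in $\bar u$, and those depending only on the column lie in $\bar v$.
\end{lemma}
\begin{proof}
Take the configuration of Fact \ref{fact:hereditary}(2), and write $\varphi=\exists\bar w\,\delta$ with $\delta$ quantifier-free. For $s<0<t$, choose witnesses $\bar w_{st}$. From the tuples $(\bar d_s,\bar d_t,c_{st},\bar w_{st})$ extract an array $(\bar a_i,\bar b_j,c_{ij},\bar w_{ij})$.

Suppose it has a splitting as described, and let $i<i'$ and $j<j'$. Then $\delta$ holds of $(\bar u_{ij},\bar v_{i'j'})$. Thus $\varphi(\bar a_i,\bar b_{j'},c)$ holds, where $c$ is either $c_{ij}$ or $c_{i'j'}$. As this finite piece of the array is realized in the original configuration, either case is a contradiction.
\end{proof}

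\subsection{Ordered Arrays}

A coordinate $x$ of an ordered array is \emph{row-led} if either $x_{ij}<x_{i'j'}$ whenever $i<i'$, or $x_{ij}>x_{i'j'}$ whenever $i<i'$. We define \emph{column-led} symmetrically.

\begin{lemma}\label{lem:led}
The following hold in an ordered array.
\begin{enumerate}
\item Each coordinate is constant, row-led, or column-led.
\item If $x$ is row-led, $y$ is any coordinate, and $i\ne i'$, then the comparison of $x_{ij}$ with $y_{i'j'}$ is strict and depends only on the order of $i$ and $i'$. The same holds for columns.
\item If $x$ is constant or row-led and $y$ is column-led, then the comparison of $x_e$ with $y_{e'}$ is the same for all $e,e'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Compare $x_{00}$ with $x_{11}$ and with $x_{1,-1}$. If either comparison is an equality then $x$ is constant, since any two translates of a quadrant meet. If the two strict comparisons agree then $x$ is row-led, and otherwise it is column-led. Pairs in a common column or row are handled by transitivity.

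(2) Suppose $x_{ij}\le y_{i'j'}$. Choose $i''$ on the same side of $i'$ as $i$, such that row $i''$ of $x$ lies below row $i$. Then $x_{i''j''}<y_{i'j'}$ for all $j''$. By invariance, $x_{ij''}<y_{i'j'}$ for all $j''$. The case $x_{ij}\ge y_{i'j'}$ is dual.

(3) If $x$ is constant, this follows from invariance. Otherwise, by (2), the comparison is the same whenever $e,e'$ differ in both indices. For given $e'$, any $x_e$ lies between two points of $x$ whose indices both differ from those of $e'$.
\end{proof}

\begin{definition}
In an ordered array, let $\bar u$ consist of the constant and row-led coordinates, and $\bar v$ of the column-led coordinates. The array is \emph{crossed} if this partition is not a splitting.
\end{definition}

The encodings of permutations in the next proof are analogs, for tuples, of those in \cite{TW4}.

\begin{proposition}\label{prop:lower}
Let $\CC$ be a hereditary class of ordered structures. If $\CC$ is not NIP, then there is a crossed array in $\CC$. If there is a crossed array in $\CC$, then $f_\CC(n)\ge\floor{n/r}!$ for all $n$.
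\end{proposition}
\begin{proof}
The first statement follows from Lemma \ref{lem:nosplit}, since a non-constant coordinate depending only on the row is row-led, and likewise for columns.

For the second, take an atomic formula $\theta(\bar u_{ij},\bar v_{i'j'})$ whose truth value is not constant, and discard the coordinates it does not use. At most $r$ remain, and at least one is row-led. Write the truth value as $\eta(\alpha,\beta)$, where $\alpha,\beta\in\{-,0,+\}$ are the signs of $i'-i$ and $j'-j$. Let $m=\floor{n/r}$. For each permutation $\pi$ of $[m]$ we choose tuples $U_1,\dots,U_m,V_1,\dots,V_m$.

\smallskip
\noindent\textbf{Case 1:} $\eta(\cdot,\beta)$ is non-constant for some $\beta\ne0$. Take $j_0$ such that $b-j_0$ has sign $\beta$ for all $b\in[m]$. Let $U_a=\bar u_{a,j_0}$ and $V_b=\bar v_{\pi(b),b}$. The values $\theta(U_a,V_b)$ determine $\pi(b)$. Indeed, if candidates $p<p'$ gave the same values, then $a=p$ would give $\eta(0,\beta)=\eta(+,\beta)$, and $a=p'$ would give $\eta(-,\beta)=\eta(0,\beta)$.

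\smallskip
\noindent\textbf{Case 2:} $\eta(\alpha,\cdot)$ is non-constant for some $\alpha\ne0$. This is symmetric to Case 1.

\smallskip
\noindent\textbf{Case 3:} Otherwise, $\eta$ takes one value at $(0,0)$ and the other value elsewhere. Let $U_a=\bar u_{a,\pi(a)}$ and $V_{\pi(a)}=\bar v_{a,\pi(a)}$. Again the values $\theta(U_a,V_b)$ determine $\pi$.

\smallskip
By Lemma \ref{lem:led}, the order type of the sequence $(U_1,\dots,U_m,V_1,\dots,V_m)$ does not depend on $\pi$. This remains true if we bring the number of points up to $n$ by adding points of a row-led coordinate from distinct later rows. An isomorphism between two of the resulting ordered structures must therefore match the named points, and so they come from the same $\pi$.
\end{proof}

\begin{example}\label{ex:sharp}
Consider the ordered $r$-uniform hypergraphs whose edges are pairwise disjoint, and in which the first $r-1$ points of each edge are consecutive. This class is hereditary. A member of size $n$ is determined by the set of first points of its edges, the set of last points, and a bijection between them. So $\floor{n/r}!\le f(n)\le 3^n\floor{n/r}!$.
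\end{example}

\section{Decomposing Ordered Structures}\label{sec:decomp}

For this section and the next, $\CC$ is an NIP hereditary class of ordered $L$-structures. All constants may depend on $\CC$, but not on the member $A\in\CC$ under consideration.

\subsection{From Tuples to Points}

Let $\Phi_q$ be the set of formulas of quantifier rank at most $q$ in at most $q$ free variables. It is finite up to equivalence and renaming. The \emph{$q$-type} of a tuple over a set $Y$ records the truth values of these formulas on entries of the tuple and elements of $Y$. For $X,Y\subseteq A$, let $p_q(X/Y)$ be the number of $q$-types over $Y$ of points of $X$. Let $t_q(X/Y)$ be the number of $q$-types over $Y$ of tuples from $X$ of length at most $q$. Both are monotone in $q$, $X$ and $Y$. The advantage of $p_q$ is that
\[
p_q(X\cup X'/Y)\le p_q(X/Y)+p_q(X'/Y).
\]

We use the following observation twice.
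\begin{itemize}
\item[$(*)$] A $0/1$ matrix with at least $2^m$ distinct rows has rows $\rho_1,\dots,\rho_m$ and columns $\gamma_1,\dots,\gamma_m$ such that $\rho_s$ and $\rho_t$ differ in column $\gamma_s$ whenever $s<t$.
\end{itemize}
To see this, let $\gamma_1$ be a non-constant column, take $\rho_1$ with the less frequent value there, and continue with the rows having the other value.

\begin{lemma}\label{lem:points}
For each $q$ there is a $q^+\ge q$ with the following property. For each $k$ there is a $K$ such that, for all $A\in\CC$ and $X,Y\subseteq A$,
\[
p_{q^+}(Y/X)\le k\quad\Longrightarrow\quad t_q(X/Y)\le K\ \text{ and }\ t_q(Y/X)\le K.
\]
\end{lemma}
\begin{proof}
Call a sequence of tuples \emph{$N$-indiscernible} over a point if it is indiscernible over that point with respect to $\Phi_N$. Fix $\varphi(\bar x;\bar y)\in\Phi_q$, with its variables divided into two non-empty groups.

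\begin{claim*}
There is an $N$ such that, whenever $(\bar a_{-N},\dots,\bar a_N)$ is $N$-indiscernible over each entry of $\bar b$ in some $A\in\CC$, we have $\varphi(\bar a_0;\bar b)\leftrightarrow\varphi(\bar a_1;\bar b)$.
\end{claim*}
\begin{claimproof}
Otherwise, by compactness, some model of $\Th(\CC)$ contains a sequence $(\bar a_t)_{t\in\Z}$ that is indiscernible over each entry of a tuple $\bar b$, but not over $\bar b$. This contradicts triviality.
\end{claimproof}

Choose $q^+=N\ge q$ that works for all such $\varphi$. Suppose $p_N(Y/X)\le k$, and consider the matrix of $\varphi$ with rows indexed by tuples from $X$ and columns by tuples from $Y$. If it has $2^m$ distinct rows, then $(*)$ gives tuples $\bar a_s$ from $X$ and $\bar b_s$ from $Y$, for $s\in[m]$, such that $\varphi(\bar a_s;\bar b_s)\not\leftrightarrow\varphi(\bar a_t;\bar b_s)$ for $s<t$.

Choose at most $k$ points representing the $N$-types over $X$ realized in $Y$. If $m$ is large in terms of $N$ and $k$, Ramsey's theorem gives a subsequence of $(\bar a_s)$ of length $2N+1$ that is $N$-indiscernible over each representative. It is then $N$-indiscernible over each point of $Y$. Taking the tuple $\bar b_s$ of its middle term contradicts the claim.

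So each of these matrices has a bounded number of distinct rows, and hence of distinct columns. This bounds both numbers of types.
\end{proof}

\subsection{Merging Intervals}

The next lemma is related to the grid theorem of Simon and Toru\'nczyk \cite{ST}.

\begin{lemma}\label{lem:nogrid}
For each $q$ there is a $k$ such that no $A\in\CC$ has intervals $I_1<\dots<I_k$ and $J_1<\dots<J_k$ with $p_q(J_j/I_i)>k$ for all $i,j$.
\end{lemma}
\begin{proof}
Suppose such intervals exist for all $k$. Let $a_i=\min I_i$ and $b_j=\min J_j$. By the product Ramsey theorem, pass to long subsequences that are mutually indiscernible for any given finite set of formulas, and renumber so that the middle intervals are $I_0$ and $J_0$. For some $\varphi(\bar x;y)\in\Phi_q$, the matrix of $\varphi$ on tuples from $I_0$ and points of $J_0$ has many distinct columns, and hence many distinct rows. Apply $(*)$ to it, and then Ramsey's theorem over the chosen $a_i$ and $b_j$.

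By compactness we obtain, for one such $\varphi$, the following in a model of $\Th(\CC)$.
\begin{itemize}
\item Mutually indiscernible increasing sequences $(a_i)_{i\in\Z}$ and $(b_j)_{j\in\Z}$.
\item A sequence $(\bar x_s)_{s\in\Z}$, indiscernible over all the $a_i$ and $b_j$, whose entries lie in $[a_0,a_1)$.
\item A point $y\in[b_0,b_1)$ with $\varphi(\bar x_0;y)\not\leftrightarrow\varphi(\bar x_1;y)$.
\end{itemize}
Each entry of each $\bar x_s$ breaks $(a_i)$, so by dp-minimality it does not break $(b_j)$. By triviality, $(b_j)$ and $(\bar x_s)$ are mutually indiscernible. But $y$ breaks both.
\end{proof}

\begin{definition}
Fix $q$, and let $\PP$ be a partition of $A$ into intervals. A part $I$ is \emph{$d$-good} if there is a set of at most $d$ parts, called \emph{exceptional} for $I$, such that the points outside those parts realize at most $d$ $q$-types over $I$.
\end{definition}

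A $d$-good part remains so when other parts are merged. The marking argument below is adapted from \cite{TW4}, and the use of Fact \ref{fact:MT} to find parts to merge goes back to Guillemot and Marx \cite{GM}.

\begin{lemma}\label{lem:good}
For each $q$ there is a $d$ such that, in every partition of a member of $\CC$ into intervals, at least half the parts are $d$-good.
\end{lemma}
\begin{proof}
Take $k$ from Lemma \ref{lem:nogrid}. Call a part $J$ \emph{rich} for $I$ if $p_q(J/I)>k$. Mark the pair $(I,J)$ if $J$ is rich for $I$, or if $J$ contains a point whose $q$-type over $I$ is realized in no earlier part that is not rich for $I$.

Suppose the matrix of marks has a division as in Fact \ref{fact:MT}, with $t=k(k+1)$. Group its row intervals, and its column intervals, into $k$ consecutive groups of $k+1$. Let $R,C\subseteq A$ be the intervals covered by a row group and a column group. We show $p_q(C/R)>k$, contradicting the choice of $k$.

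This is clear if some part in $C$ is rich for some part in $R$. Otherwise, take marked pairs $(I_s,J_s)$ with $I_s\subseteq R$ and with $J_0<\dots<J_k$ in $C$. Each $J_s$ contains a point whose type over $I_s$ is not realized in $J_0\cup\dots\cup J_{s-1}$. These $k+1$ points have distinct types over $R$.

So if there are $m$ parts, there are at most $cm$ marks, and at least half the parts $I$ have at most $2c$ marks in their row. For such $I$, declare the rich parts exceptional. Every type realized in a remaining part is realized in a marked part that is not rich, so there are at most $2ck$ such types.
\end{proof}

\subsection{The Decomposition}

Given a graph on the parts of a partition, and a set $S$ of parts, let $F(S)$ be the union of the parts that are neither in $S$ nor adjacent to a member of $S$.

\begin{proposition}\label{prop:decomp}
There is a $w$ such that every non-empty $A\in\CC$ has partitions $\PP_0,\dots,\PP_h$ into intervals, and a graph $G_\ell$ on each $\PP_\ell$, satisfying the following.
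\begin{enumerate}
\item $\PP_0$ consists of singletons and $\PP_h=\{A\}$. Each part of $\PP_{\ell+1}$ is a union of at most three parts of $\PP_\ell$, its children, and $\sum_\ell|\PP_\ell|\le6|A|$.
\item $G_\ell$ has maximum degree at most $w$, and for $\ell<h$, adjacent parts have equal or adjacent parents.
\item If $S\subseteq\PP_\ell$ and $|S|\le r$, then the tuples of length at most $r$ from $\bigcup S$ realize at most $w$ quantifier-free types over $F(S)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $q_0=r$ and $q_{i+1}=q_i^+$. Take $d$ from Lemma \ref{lem:good} for $q=q_3$, large enough that every singleton part is $d$-good, and let $D=3d$.

We construct the partitions so that all their parts are $D$-good. Suppose $\PP_\ell$ has $m\ge2$ parts. Group them into consecutive pairs, with one triple if $m$ is odd. In the partition into groups, at least half the groups are $d$-good. Form $\PP_{\ell+1}$ by merging just those groups. They are $D$-good in $\PP_{\ell+1}$, and the unmerged parts remain $D$-good. There are at least $m/3$ groups, so $|\PP_{\ell+1}|\le5m/6$. This gives (1).

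If $J$ is not exceptional for $I$, then $p_{q_3}(J/I)\le D$. Lemma \ref{lem:points} then bounds both $p_{q_2}(J/I)$ and $p_{q_2}(I/J)$ by a constant $K$. Join distinct parts $I,J\in\PP_\ell$ if one of these two numbers exceeds $K$. All neighbors of $I$ are exceptional for $I$, and the numbers can only increase on passing to parents. This gives (2).

Finally, for any part $I$, the set $F(\{I\})$ is covered by the parts that are not exceptional for $I$, together with at most $D$ non-adjacent parts. So
\[
p_{q_2}(F(\{I\})/I)\le D+DK.
\]
By Lemma \ref{lem:points}, $p_{q_1}(I/F(\{I\}))$ is bounded. Summing over $I\in S$, we see that $p_{q_1}(\bigcup S/F(S))$ is bounded. By Lemma \ref{lem:points} once more, so is $t_{q_0}(\bigcup S/F(S))$. Since $\Phi_{q_0}$ contains the atomic formulas, this gives (3).
\end{proof}

\section{Moving to the Language of Permutations}\label{sec:coding}

We now recover $A$ from its decomposition and a bounded amount of information at each part. The method is similar to the use of local types in \cite{TW1,GPPT}.

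\subsection{States}

Fix a decomposition of $A$ as in Proposition \ref{prop:decomp}. Regard the parts of $\PP_\ell$ as the \emph{nodes} at level $\ell$ of a tree, whose leaves are the points of $A$. Color the nodes with a bounded number of colors, so that distinct nodes get distinct colors if they are siblings or are within distance $2r$ in some $G_\ell$. This can be done greedily, as the degrees are bounded.

Tuples in this section are non-empty and of length at most $r$. The \emph{support} of a tuple at level $\ell$ is the sequence of nodes containing its entries. The components of the subgraph of $G_\ell$ induced on the support divide the tuple into subtuples, its \emph{components} at level $\ell$. The tuple is \emph{connected} at level $\ell$ if it has one component, and it is then connected at all higher levels.

For each connected support $S$, number the quantifier-free types over $F(S)$ of the tuples with that support by an initial segment of $[w]$. The \emph{value} of a connected tuple at level $\ell$ consists of the colors of its support and the number of its type. Values range over a fixed finite set $\Sigma$. The \emph{state} of the tuple is the pair $(I,s)$, where $I$ is the first node of its support and $s$ is its value. By the choice of colors, the state determines the support $S$ and the type over $F(S)$.

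\begin{lemma}\label{lem:states}
Suppose $\bar a$ is connected at level $\ell+1$. Then its state there is determined by the division of its positions into components at level $\ell$, together with the states of those components.
\end{lemma}
\begin{proof}
Let $\bar a'$ be another tuple with the same data. The two tuples have the same support at level $\ell$, and so the same support $S$ at level $\ell+1$. Let $S_1$ be the support of a component at level $\ell$. Then $F(S_1)$ contains the other components of both tuples, and it contains $F(S)$ by Proposition \ref{prop:decomp}(2). So we may replace the components of $\bar a$ by those of $\bar a'$, one at a time, without changing the quantifier-free type over $F(S)$.
\end{proof}

Attach a \emph{table} to each node $J$ above the leaves. For a connected tuple whose support begins with $J$, the table takes as input the colors of that support, the division into components one level down, and the values of those components. It returns the value of the tuple. Since siblings have distinct colors, $J$ and the input determine the states of the components, so the table is well-defined by Lemma \ref{lem:states}. The root carries a further table, giving the quantifier-free type over $\emptyset$ corresponding to each value. There are boundedly many possible tables.

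\begin{proposition}\label{prop:count}
There is a $c$ such that $f_\CC(n)\le c^n$ for all $n$.
\end{proposition}
\begin{proof}
Let $A$ have universe $[n]$ with the usual order. At level $0$, the value of a tuple is determined by the colors of its support. So the tree, the graphs, the colors and the tables determine all values, and hence determine $A$.

There are at most $6n$ nodes. The tree is specified by recording, level by level, which nodes are first children. Given $G_{\ell+1}$, a node at level $\ell$ has at most $3(w+1)$ possible neighbors. Thus the graphs, like the colors and tables, are specified by boundedly many bits per node.
\end{proof}

\subsection{A Binary Encoding}

\begin{proposition}\label{prop:transduce}
$\CC$ is a transduction of a proper permutation class.
\end{proposition}
\begin{proof}
\setcounter{claim}{0}
Let $T(A)$ be the following binary structure on the nodes. It has the tree order $\preceq$, the union $E$ of the graphs $G_\ell$, and unary predicates for the colors and tables. For $s,s'\in\Sigma$ it also has a relation $P_{ss'}(I,J)$, which holds if $I\preceq J$ and some tuple has states $(I,s)$ and $(J,s')$ at the respective levels.

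By Lemma \ref{lem:states}, the state of a connected tuple determines all its later states. So if $I\preceq J\preceq J'$, then
\begin{equation}\label{eq:compose}
P_{ss''}(I,J')\iff P_{ss'}(I,J)\text{ and }P_{s's''}(J,J')\text{ for some }s'.
\end{equation}

\begin{claim}
$A$ is uniformly definable on the leaves of $T(A)$.
\end{claim}
\begin{claimproof}
Given an ancestor $J$ of $a_1$, a tuple $\bar a$ is connected at the level of $J$ iff there are ancestors $J_i$ of the $a_i$, with $J_1=J$, that induce a connected $E$-subgraph. This is a first-order condition, and it identifies the support.

We define ``$\bar a$ has state $(J,s)$'' by induction on the length of $\bar a$. Let $I\preceq J$ be the lowest ancestor of $a_1$ at whose level $\bar a$ is connected. If $I$ is a leaf, the value $s_0$ there is read from the colors. Otherwise the components one level down are shorter than $\bar a$. Their values are definable by induction, and the table at $I$ gives $s_0$. The value at $J$ is then the $s$ for which $P_{s_0s}(I,J)$ holds. The value at the root gives the quantifier-free type of $\bar a$.
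\end{claimproof}

\begin{claim}
The structures $T(A)$ have bounded twin-width.
\end{claim}
\begin{claimproof}
Define a partition $\mathcal Q_\ell$ of the nodes as follows. Nodes at level at least $\ell$ are singletons. A lower node $I$ is grouped according to its ancestor $J$ at level $\ell$ and the set of $(s,s')$ for which $P_{ss'}(I,J)$ holds. There are at most $b=2^{|\Sigma|^2}$ groups below each $J$.

By \eqref{eq:compose}, each group forms a homogeneous pair with each node at level at least $\ell$. No relations hold between groups below distinct non-adjacent nodes. So $\mathcal Q_\ell$ has degree at most $(w+1)b$.

Also by \eqref{eq:compose}, each part of $\mathcal Q_{\ell+1}$ is a union of at most $3(b+1)$ parts of $\mathcal Q_\ell$. Hence every partition between these two has bounded degree. Finally, $\mathcal Q_0$ consists of singletons and $\mathcal Q_h$ has at most $b+1$ parts.
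\end{claimproof}

The result follows from Fact \ref{fact:perm}, as transductions compose.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ordered}]
Propositions \ref{prop:count} and \ref{prop:transduce} show that (1) implies (2) and (3). Proposition \ref{prop:lower} gives the lower bound, and with it $(2)\Rightarrow(1)$. We noted $(3)\Rightarrow(1)$ in Section \ref{sec:background}.
\end{proof}

\section{Removing the Order}\label{sec:unordered}

We first show that in a distal class the coordinates of an array fall into two kinds, just as they do in the presence of an order. We then construct an order that respects this division.

\subsection{The Obstructions to Distality}

\begin{definition}
A coordinate $x$ of an array is \emph{horizontal} if its rows $(x_{ij})_{j\in\Q}$ are mutually indiscernible for quantifier-free formulas, and \emph{vertical} if its columns $(x_{ij})_{i\in\Q}$ are. The array is \emph{tame} if the following hold.
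\begin{enumerate}
\item Each non-constant coordinate is horizontal or vertical, but not both.
\item The horizontal coordinates, which include the constant ones, and the remaining coordinates form a splitting.
\end{enumerate}
\end{definition}

If an array is not tame, this is witnessed by at most $r$ of its coordinates.

\begin{proposition}\label{prop:tame}
A hereditary class $\CC$ is distal iff every array in $\CC$ is tame.
\end{proposition}
\begin{proof}
Suppose $\CC$ is not distal. If it is not asymmetric, it has a countably infinite symmetric limit. Indexed bijectively by $\Q^2$, this is an array whose one coordinate is both horizontal and vertical. If $\CC$ is not NIP, the array of Lemma \ref{lem:nosplit} is not tame, since a coordinate depending only on the row is horizontal, and one depending only on the column is vertical.

Now suppose $\CC$ is distal, and consider an infinite array in $\CC$. It is monadically NIP, and we compute types in the array itself. The sequences $I=(\bar c_{i1})_{i<1}$ and $J=(\bar c_{1j})_{j<1}$ are mutually indiscernible. We say that a coordinate $x$ breaks $I$, or $J$, if $x_{ij}$ does for some, equivalently all, $i,j<1$. By dp-minimality, no coordinate breaks both.

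\begin{claim*}
If $x$ does not break $J$ then it is horizontal. If it does not break $I$ then it is vertical.
\end{claim*}
\begin{claimproof}
We prove the first statement. By invariance, each row of $x$ is indiscernible over each point of an earlier row, and so by triviality over the whole earlier row.

Now let $i<i'$. Two increasing tuples of the same length from row $i$ have the same type over $x_{i'j}$ for large $j$. All points of row $i'$ have the same type over row $i$, so this holds for every $j$. Thus each row is indiscernible over each point of every other row, and we finish by triviality.
\end{claimproof}

Suppose $x$ is both horizontal and vertical. Then the quantifier-free type of a tuple of its points from distinct rows and distinct columns depends neither on the order of the rows nor on that of the columns. So the diagonal $\{x_{ii}\}$ is symmetric, and hence finite. By invariance $x_{ij}=x_{i'j'}$ whenever $i<i'$ and $j<j'$, so $x$ is constant. This proves (1). It also shows that the non-constant horizontal coordinates break $I$, and the non-constant vertical ones break $J$.

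Let $\bar u$ consist of the horizontal coordinates and $\bar v$ of the rest, and consider indices below $1$. No coordinate in $\bar u$ breaks $J$, so by triviality $(\bar u_{ij})_{i<1}$ and $J$ are mutually indiscernible. Each entry of $\bar v_{i'j'}$ breaks $J$, and so does not break $(\bar u_{ij})_{i<1}$. By triviality, the type of $(\bar u_{ij},\bar v_{i'j'})$ does not depend on $i$. Symmetrically it does not depend on $j'$, the constant coordinates playing no role. By invariance it is the same for all indices, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decide}]
List the arrays of length at most $r$ that are not tame; tameness can be read from the table of an array. By Proposition \ref{prop:tame}, this is the required list. A class given by forbidden structures is distal iff each listed array embeds one of them. Whether a structure of size $n$ embeds in an array can be checked on an $n\times n$ piece. The last statement will follow from Theorem \ref{thm:distal}.
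\end{proof}

\subsection{Constructing the Order}

For tournaments, Geniet and Thomass\'e \cite{GT} use the order given by a binary search tree. We use a search tree that records the whole quantifier-free type of a point over the earlier pivots, as in the Erd\H os--Rado proof of Ramsey's theorem. The sequence in which the tests are made will matter.

A \emph{formal test} consists of positive integers $t_1>\dots>t_p$, where $0\le p<r$, and an atomic formula $\theta(x;z_1,\dots,z_p)$. Order the formal tests lexicographically by $(t_1,\dots,t_p)$, putting initial segments first, and break ties by a fixed ordering of the formulas. This has order type $\omega$.

Given a finite structure $A$, we build a binary tree whose nodes are subsets of $A$, with root $A$. A node $X$ with one point is a leaf. At any other node $X$, take the next formal test. If it is the first to mention the index $t$, choose any point of $X$ as the \emph{pivot} $b_t$ for all branches through this node. Then divide $X$ into a left and a right child according to the truth value of $\theta(x;b_{t_1},\dots,b_{t_p})$, omitting an empty child.

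The tests include $x=b_t$, so the pivots along a branch are distinct and the process ends. Let $<$ be the left-to-right order of the leaves. Since $b_t$ is chosen after all tests on $b_1,\dots,b_{t-1}$ have been made, we have the following along any branch.
\begin{itemize}
\item[$(\dagger)$] The pivots $b_{t'}$ with $t'\ge t$ all have the same quantifier-free type over $b_1,\dots,b_{t-1}$.
\end{itemize}

\begin{proposition}\label{prop:order}
Let $\CC$ be a distal hereditary class. Order each $A\in\CC$ as above, and let $\CC^<$ be the class of substructures of the resulting structures $(A,<)$. Then $\CC^<$ is NIP.
\end{proposition}
\begin{proof}
\setcounter{claim}{0}
By Proposition \ref{prop:lower}, it suffices to show that no array in $\CC^<$ is crossed. The $L$-reduct of such an array is tame, and the words horizontal and vertical will refer to $L$-reducts.

We will show that no row-led coordinate is vertical. By symmetry, no column-led coordinate is horizontal. The partition into constant or row-led coordinates and column-led coordinates is then the splitting provided by tameness. By Lemma \ref{lem:led}(3) it remains a splitting when $<$ is added, so the array is not crossed.

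Suppose then that $x$ is row-led and vertical. Realize an $N\times N$ piece of $x$ in some $(A,<)$.

\begin{claim}\label{claim:branch}
There is a branch of the search tree, and a set of rows whose size tends to infinity with $N$, with the following property, after possibly reversing the indexing of the rows. All points of these rows leave the branch, and those in an earlier row leave strictly before those in a later row.
\end{claim}
\begin{claimproof}
The rows have disjoint convex hulls. Mark the least point of each. Starting at the root, always move to a child with at least half the current marks. Marks then leave this branch at $\log_2N$ or more nodes, and at half or more of these nodes they leave to the same side.

Choose one mark leaving to that side at each such node, and list these as $a_1<a_2<\cdots$. The row of $a_s$ lies in $[a_s,a_{s+1})$, so its points leave the branch at nodes between those at which $a_s$ and $a_{s+1}$ leave. Discard the last mark and keep every second row.
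\end{claimproof}

Let $y$ be the leaf of this branch, and let $\prec$ be a linear order on $A$ that arranges the pivots of the branch in the order they were chosen. Let $\theta(x;\bar z_{ij})$ be the test at which $x_{ij}$ leaves the branch, where $\bar z_{ij}$ is a $\prec$-decreasing tuple of pivots. By the product Ramsey theorem we may assume $\theta$ is fixed.

Letting $N$ grow, extract an array $(x_{ij},y,\bar z_{ij})$ in the language $L\cup\{\prec\}$. Its $L$-reduct is in $\CC$, and so is tame. The coordinate $y$ is constant, and $x$ is still non-constant and vertical. Divide $\bar z$ into the coordinates $\bar u$ that are constant or row-led for $\prec$, and the coordinates $\bar v$ that are column-led for $\prec$.

\begin{claim}\label{claim:pivots}
The coordinates in $\bar u$ are horizontal, and those in $\bar v$ are not.
\end{claim}
\begin{claimproof}
By tameness and symmetry, it suffices to show that a row-led coordinate $z$ of $\bar z$ is not vertical. Suppose it is, and consider a tuple of its points from distinct columns. The quantifier-free $L$-type of this tuple does not depend on the rows used. So we may move any chosen entry to a row making it $\prec$-greater than all the others. By $(\dagger)$, we may then move it along that row to any unused column without changing the type.

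Such moves connect all tuples of distinct columns of a given length. Thus the points $z_{ii}$ form an infinite symmetric structure, contradicting asymmetry.
\end{claimproof}

By the choice of the tests,
\[
\theta(x_{ij};\bar u_{ij},\bar v_{ij})\not\leftrightarrow\theta(y;\bar u_{ij},\bar v_{ij}).
\]
By Claim \ref{claim:pivots} and tameness, $(y,\bar u)$ and $(x,\bar v)$ form a splitting of the $L$-reduct. So for $i'<i$ we also have
\begin{equation}\label{eq:earlier}
\theta(x_{ij};\bar u_{i'j},\bar v_{ij})\not\leftrightarrow\theta(y;\bar u_{i'j},\bar v_{ij}).
\end{equation}
By Lemma \ref{lem:led}(3), the parameters in \eqref{eq:earlier} again form a $\prec$-decreasing tuple of pivots, and so they specify a formal test.

By Claim \ref{claim:branch}, the tuples $\bar z_{ij}$ increase lexicographically with the row, whatever the columns. Hence the first non-constant coordinate of $\bar z$ is row-led and increasing, and in particular belongs to $\bar u$. The test in \eqref{eq:earlier} is therefore made before the one at which $x_{ij}$ leaves the branch. But then $x_{ij}$ and $y$ give the same answer to it, a contradiction.
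\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distal}]
Proposition \ref{prop:order} gives $(1)\Rightarrow(4)$. By Theorem \ref{thm:ordered}, (4) implies (2) and (3). Each of these implies (1), by Fact \ref{fact:hereditary}(3) and the remarks on transductions in Section \ref{sec:background}.

If the conditions fail, then $\CC$ contains the age of one of the finitely many arrays of length at most $r$ that are not tame. That age is asymmetric and not distal, so it is not NIP. Applying Fact \ref{fact:hereditary}(3) to these finitely many ages gives a $k$ depending only on $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tww}]
A class of reducts of a distal hereditary class is a transduction of a proper permutation class, by Theorem \ref{thm:distal}.

Conversely, such a transduction can be extended to define a linear order, using the first order of the permutation and the numbering of the copies. The substructures of the resulting ordered members of the class again form a transduction of the permutation class. So they form an NIP hereditary class of ordered structures, which is distal. The statement about graphs follows from Fact \ref{fact:perm}.
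\end{proof}

\section{Questions}

We have determined the size of the jump only in the ordered case.

\begin{question}
If $\CC$ is asymmetric and not NIP, must $f_\CC(n)\ge\floor{n/r}!/c^n$ for some $c$?
\end{question}

The binary structure $T(A)$ of Section \ref{sec:coding} depends on a choice of decomposition, which we have not shown to be definable in $A$.

\begin{question}
Is every NIP hereditary class of ordered structures uniformly interdefinable, possibly after adding unary predicates, with a class of binary structures on the same universes?
\end{question}

\begin{thebibliography}{99}

\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris, \emph{Hereditary properties of partitions, ordered graphs and ordered hypergraphs}, European J. Combin. 27 (2006), 1263--1281.

\bibitem{TW4} \'E. Bonnet, U. Giocanti, P. Ossona de Mendez, P. Simon, S. Thomass\'e and S. Toru\'nczyk, \emph{Twin-width IV: ordered graphs and matrices}, J. ACM 71 (2024).

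\bibitem{TW1} \'E. Bonnet, E. J. Kim, S. Thomass\'e and R. Watrigant, \emph{Twin-width I: tractable FO model checking}, J. ACM 69 (2022).

\bibitem{BNOST} \'E. Bonnet, J. Ne\v set\v ril, P. Ossona de Mendez, S. Siebertz and S. Thomass\'e, \emph{Twin-width and permutations}, Log. Methods Comput. Sci. 20 (2024).

\bibitem{Thesis} S. Braunfeld, \emph{Infinite limits of finite-dimensional permutation structures, and their automorphism groups: between model theory and combinatorics}, Ph.D. thesis, Rutgers University, 2018, arXiv:1805.04219.

\bibitem{BL1} S. Braunfeld and M. C. Laskowski, \emph{Characterizations of monadic NIP}, Trans. Amer. Math. Soc. Ser. B 8 (2021), 948--970; corrigenda, ibid. 11 (2024), 1226--1232.

\bibitem{BL2} S. Braunfeld and M. C. Laskowski, \emph{Existential characterizations of monadic NIP}, Comm. Amer. Math. Soc. 6 (2026), 244--267.

\bibitem{BL3} S. Braunfeld and M. C. Laskowski, \emph{Indiscernibles in monadically NIP theories}, arXiv preprint, 2024.

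\bibitem{GPPT} J. Gajarsk\'y, M. Pilipczuk, W. Przybyszewski and S. Toru\'nczyk, \emph{Twin-width and types}, Proceedings of ICALP 2022.

\bibitem{GT} C. Geniet and S. Thomass\'e, \emph{First order logic and twin-width in tournaments}, Proceedings of ESA 2023.

\bibitem{GM} S. Guillemot and D. Marx, \emph{Finding small patterns in permutations in linear time}, Proceedings of SODA 2014, 82--101.

\bibitem{KM} M. Klazar and A. Marcus, \emph{Extensions of the linear bound in the F\"uredi--Hajnal conjecture}, Adv. in Appl. Math. 38 (2007), 258--266.

\bibitem{MT} A. Marcus and G. Tardos, \emph{Excluded permutation matrices and the Stanley--Wilf conjecture}, J. Combin. Theory Ser. A 107 (2004), 153--160.

\bibitem{Simon} P. Simon, \emph{Distal and non-distal NIP theories}, Ann. Pure Appl. Logic 164 (2013), 294--318.

\bibitem{ST} P. Simon and S. Toru\'nczyk, \emph{Ordered graphs of bounded twin-width}, arXiv:2102.06881, 2021.

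\end{thebibliography}

\end{document}
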